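\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb,enumerate}
\parskip\medskipamount

\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\title{Motivic decomposition types of quadrics and multiples of Pfister forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent The decompositions of the Chow motives of anisotropic quadrics are studied. It is shown that all of them are assembled from the periodic patterns that occur for multiples of Pfister forms: the motivic decomposition type of an $n$-dimensional form is given by an explicit rule in terms of $\lceil\log_2n\rceil$ integers and an equivalence relation on some of their indices. Every admissible sequence of integers is realised, as is a family of the equivalence relations. It follows that the motive of a quadric of positive dimension has at most $\lceil\log_2n\rceil-1$ indecomposable summands up to Tate shift, a bound attained for every odd $n$, and that there are $2^{(\frac12+o(1))(\log_2n)^2}$ types in dimension $n$. For $n\leqs 15$, the types are determined completely.
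\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the isotropy of a quadratic form $q$ over field extensions has been deduced from the Chow motive of its projective quadric. Over an algebraic closure, this motive is a sum of Tate motives. The indecomposable summands over the ground field divide these Tate motives into classes, and the resulting partition is Vishik's \emph{motivic decomposition type} of $q$. It determines the first Witt index $i_1(q)$ and constrains all the higher ones. This article addresses the problem of deciding which partitions can occur.

Multiples of Pfister forms supply the basic examples. If $\pi$ is an anisotropic Pfister form, then the Witt index of $\pi\otimes\varphi$ is divisible by $\dim\pi$, and O'Shea \cite[Theorem 2.5]{O} proved that $i_1(\pi\otimes\varphi)\geqs(\dim\pi)i_1(\varphi)$ when the product is anisotropic. On the motivic side, the divisibility appears as a periodicity, with the Tate motives being grouped along arithmetic progressions (see \cite{V1}, and \cite{M} for certain subforms).

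For arbitrary forms, the main restrictions known are Karpenko's theorem on the values of $i_1$ \cite{K}, with its refinements in \cite{EKM}, and Vishik's theorem that excellent forms have the finest type in each dimension \cite{V5}. Petrov and Semenov \cite{PS} obtained further connections between Tate motives from the $J$-invariant, and Lavrenov and Sechin \cite{LS} compared the type with its analogue in Morava $K$-theory. To our knowledge, the possible types have been described only in small dimensions (see \cite{V2}) and for special forms or fields (see \cite{Ro} and \cite{BSZ}).

Our main result, Theorem~\ref{main}, describes the type of every anisotropic form. Label the Tate motives of an $n$-dimensional form by the non-zero integers $p\equiv n-1\pmod 2$ with $|p|<n$. We show that there is a unique way of cutting these labels into intervals, symmetrically about zero and according to a set of dimensions that we call \emph{saturated}, and of colouring the intervals, so that the following holds. Intervals whose centres have the same $2$-adic valuation have the same colour; intervals of the same colour have the same length; and \emph{two Tate motives belong to the same indecomposable summand precisely when they occupy the same place in intervals of the same colour}. As a consequence, the number of different summands, up to Tate shift, is at most logarithmic in $n$ (Corollary~\ref{log}).

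In the converse direction, Theorem~\ref{real} uses multiples of Pfister forms to realise every saturated set, both with its finest colouring and with a family of coarser ones. This determines the logarithm of the number of types asymptotically (Corollary~\ref{count}), and it gives a complete classification for $n\leqs15$ (Corollary~\ref{small}). We do not prove that every colouring occurs in higher dimensions. This is the only part of the classification that is left open (Question~\ref{open}).

The proof of Theorem~\ref{main} uses Vishik's elementary classes on orthogonal Grassmannians \cite{V3}, \cite{V4}, taken modulo numerical equivalence, in the spirit of \cite{V6}, over a field of the generic splitting tower. Lavrenov, Sechin and Zhykhovich \cite{LSZ} recently used quotients of the Chow rings of these varieties to define intermediate $J$-invariants and to characterise virtual Pfister neighbours. The sets $\Sigma$ of Section~\ref{grass} are closely related to their invariants. The idea that a non-rational class forces connections is taken from \cite{PS}, where the classical $J$-invariant is used. What we show is that these classes account for \emph{all} connections, that only two of them matter at each stage of the tower, and that the second of the two is tightly constrained.

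All fields have characteristic different from two, and all forms are regular. We refer to \cite{EKM} for the basic theory. For a form $q$ over $F$, the \emph{splitting pattern} of $q$ is
$$S(q)=\{\dim(q_L)_{\an}\mid L/F\text{ field extension}\}.$$
Its elements are the dimensions attained in Knebusch's generic splitting tower of $q$ \cite[\S25]{EKM}. We write $v$ for the $2$-adic valuation on $\mathbb{Z}$, and $\Ch$ for Chow groups modulo $2$. Motives have coefficients in $\mathbb{F}_2$.

Let $q$ be anisotropic of dimension $n\geqs2$, with projective quadric $X$. Over an algebraic closure, $\Ch(X)$ has the basis $h^a,l_a$ for $0\leqs a<\lfloor n/2\rfloor$, where $h$ is the hyperplane class and $l_a$ is the class of an $a$-dimensional linear subspace. Set
$$p_a=n-1-2a,\qquad \Lambda_n=\{p\in\mathbb{Z}\mid 0<|p|<n,\ p\equiv n-1\ (\mathrm{mod}\ 2)\}.$$
We let $-p_a$ label the Tate motive of degree $a$, and $p_a$ that of degree $n-2-a$. A subset $B\subset\Lambda_n$ is \emph{rational} if the class
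$$\theta_B=\sum_{-p_a\in B}h^a\times l_a+\sum_{p_a\in B}l_a\times h^a$$
is defined over $F$. Every class of codimension $n-2$ on $X\times X$ that is defined over $F$ equals some $\theta_B$, up to a term $h^a\times h^a$. The rational subsets are the unions of the classes of an equivalence relation $P(q)$ on $\Lambda_n$. This is the motivic decomposition type: its classes, which we call the \emph{classes of $q$}, correspond to the summands in a complete decomposition of the motive of $X$. It is invariant under $p\mapsto-p$, and each class of $(q_L)_{\an}$ lies in a class of $q$. See \cite[\S\S3--4]{V2} and \cite[\S\S72--73]{EKM} for these facts.

For integers $0\leqs a<b\leqs n$ of the same parity as $n$, we define the \emph{arc}
$$A(a,b)=\bigl\{\{p,\,p-a-b\}\mid p\in\Lambda_n,\ a<p<b\bigr\},$$
with \emph{centre} $m=\frac12(a+b)$ and \emph{radius} $m-a$. The arc is \emph{short} if its radius is at most $2^{v(m)}$, and \emph{moderate} if its radius is at most $3\cdot2^{v(m)}$. For $d\geqs2$, we set $d^*=2^k-d$, where $2^{k-1}<d\leqs2^k$. The arc $A(d^*,d)$ is short. We put
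$$\E(0)=\E(1)=\emptyset,\qquad \E(d)=A(d^*,d)\cup\E(d^*).$$
An equivalence relation \emph{contains} a set of pairs if the two members of each pair are equivalent.

We will use the following three results, which are \cite[Theorem 1.3]{V5} (applied to the forms $(q_L)_{\an}$), \cite[Theorem 4.15]{V2}, and a consequence of \cite[Theorem 2]{WS}.

\begin{theorem}\label{exc} $($Vishik$)$ If $q$ is anisotropic, then $\E(d)\subset P(q)$ for every $d\in S(q)$.
\end{theorem}

\begin{theorem}\label{transfer} $($Vishik$)$ Let $q$ and $q'$ be anisotropic forms over $F$, and let $p\in\Lambda_{\dim q}$ and $p'\in\Lambda_{\dim q'}$ be positive. Suppose that, for every extension $L/F$,
$$\dim(q_L)_{\an}<p\iff\dim(q'_L)_{\an}<p'.$$
If $-p$ is the least element of a class of $q$, then $-p'$ is the least element of a class of $q'$, and the corresponding summands are isomorphic up to Tate shift.
\end{theorem}

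\begin{theorem}\label{WS} $($Wadsworth, Shapiro$)$ If $\pi$ is an anisotropic Pfister form, then the Witt index of $\pi\otimes\varphi$ is divisible by $\dim\pi$ for every form $\varphi$.
\end{theorem}

\section{Basic properties of saturated sets}

For $k\geqs0$ and $x\in\mathbb{Z}$, let $\delta_k(x)$ be the distance from $x$ to the nearest odd multiple of $2^k$. The function $\delta_k$ is even and has period $2^{k+1}$. Let $D$ be a finite set of non-negative integers of the same parity, with largest element $n\geqs2$. We set
$$\rho_k=\min_{d\in D}\delta_k(d),\qquad \widehat D=\{d\geqs0\mid d\equiv n\ (\mathrm{mod}\ 2),\ \delta_k(d)\geqs\rho_k\text{ for all }k\},$$
and call $D$ \emph{saturated} if $\widehat D=D$. The set $T=\widehat D$ is saturated, with the same numbers $\rho_k$. Its least element is $0$ or $1$. Its largest element is $n$, since $\rho_k=2^k-n$ when $2^k\geqs n$. Thus $T$ is determined by $n$ and the $\lceil\log_2n\rceil$ numbers $\rho_k$ with $2^k<n$.

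The \emph{gaps} of $T$ are the open real intervals between consecutive elements of $T$, together with their negatives. For an integer $c\neq0$, let $I(c)$ be the open interval with centre $c$ and radius $\rho_{v(c)}$. This radius is at most $2^{v(c)}$. By definition, $T$ consists of the non-negative integers of the parity of $n$ that lie in no $I(c)$.

\begin{lemma}\label{gaps} Let $T=\widehat D$.
\begin{enumerate}[$(i)$]
\item The gaps of $T$ are the maximal ones among the non-empty intervals $I(c)$ with $0<|c|<n$.
\item If $d\in T$ and $d\geqs2$, then $d^*\in T$.
\item For each $k$, the number $2^k-\rho_k$ is obtained from an element of $D$ by applying $d\mapsto d^*$ zero or more times. In particular, it belongs to $T$.
\end{enumerate}
\end{lemma}

\begin{proof} The endpoints of $I(c)$ are congruent to $\pm d$ modulo $2^{v(c)+1}$ for some $d\in D$. Hence they lie in no $I(c')$ with $v(c')\leqs v(c)$, and any two of our intervals are nested or disjoint. If $p\in\Lambda_n$, then $\rho_{v(p)}$ is odd, so that $(p-1,p+1)\subset I(p)$. Each gap is therefore covered by the intervals $I(c)$ that it contains. Being connected, it is one of them. This proves $(i)$.

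If $d^*=2^l-d$, then $\delta_k(d^*)=\delta_k(d)$ for $k<l$, while $\delta_k(d^*)\geqs\delta_k(d)$ for $k\geqs l$. This proves $(ii)$. For $(iii)$, take $d\in D$ with $\delta_k(d)=\rho_k$, and replace $d$ by $d^*$ until $d\leqs2^k$. These steps do not change $\delta_k(d)$.
\end{proof}

A gap $I(c)$ has \emph{order} $v(c)$, and the \emph{orders of $T$} are the orders of its gaps. An element $p\in\Lambda_n$ in the gap $I(c)$ has \emph{order} $v(c)$ and \emph{offset} $p-c$.

A \emph{colouring} of $T$ is an equivalence relation $\approx$ on its orders such that $j\approx k$ implies $\rho_j=\rho_k$. Its classes are the \emph{colours}. We define $P(T,\approx)$ to be the equivalence relation on $\Lambda_n$ under which two elements are equivalent if they have the same offset and their orders have the same colour. We write $P(T)$ when the colouring is \emph{discrete}, that is, when every colour is a singleton.

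The order of $p$ is the largest $k$ with $\delta_k(p)<\rho_k$. Consequently,
\begin{equation}\label{cong}
\text{if $p\equiv p'\ (\mathrm{mod}\ 2^k)$ and both have order less than $k$, they are $P(T)$-equivalent.}
\end{equation}

\begin{example} The set $T=\{1,3,5,11\}$ is saturated. Its positive gaps have centres $2,4,8$ and radii $1,1,3$. The classes of $P(T)$ are
$$\{-2,2\},\quad\{-4,4\},\quad\{-10,6\},\quad\{-8,8\},\quad\{-6,10\}.$$
There is one other colouring, which merges the first two classes. For the saturated set $\{1,3,5,7,9\}$, the classes of $P(T)$ are $\{\pm2,\pm6\}$, $\{\pm4\}$ and $\{\pm8\}$, and each of the five ways of grouping them comes from a colouring.
\end{example}

Let $a<b$ be elements of $T$. We call $A(a,b)$ \emph{balanced} if $\rho_{v(c)}=\rho_{v(a+b-c)}$ for all integers $c\in(a,b)$. In this case, Lemma~\ref{gaps}~$(i)$ shows that the reflection $x\mapsto a+b-x$ permutes the gaps between $a$ and $b$. The arc then pairs each such gap $I(c)$ with the gap $I(c-a-b)$, which has the same radius, and it preserves offsets.

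\begin{lemma}\label{short} A short arc with endpoints in $T$ is balanced, and its reflection preserves the orders of the gaps. It is therefore contained in $P(T)$.
\end{lemma}

\begin{proof} If $m$ is the centre and $0<|c-m|<2^{v(m)}$, then $v(c)=v(c-m)=v(2m-c)$.
\end{proof}

\begin{lemma}\label{gen} For $T=\widehat D$, the relation $P(T)$ is generated by the sets $\E(d)$ with $d\in D$. Moreover, $I(2^k)$ is a gap for every order $k$ of $T$.
\end{lemma}

\begin{proof} Let $\sim$ be the relation that they generate. It is contained in $P(T)$ by Lemmas~\ref{gaps}~$(ii)$ and~\ref{short}. Let $I(c)$ be a gap of order $k$ with $2^j\leqs c<2^{j+1}$. Its right endpoint $b$ satisfies $2^j<b\leqs2^{j+1}$, and hence $b\leqs2^{j+1}-\rho_{j+1}$. By Lemma~\ref{gaps}~$(iii)$, we have $p\sim p-2^{j+1}$ whenever $b^*<p<b$.

If $c=2^j$, this gives $c+x\sim-c+x$ for each offset $x$. Otherwise, put $c'=2^{j+1}-c<c$. Lemma~\ref{short}, applied to $A(b^*,b)$, shows that $I(c')$ is a gap of order $k$, and we have $\pm c+x\sim\mp c'+x$. By induction on $c$, the interval $I(2^k)$ is a gap and $\pm c+x\sim2^k+x$.
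\end{proof}

For an equivalence relation $P$ on $\Lambda_n$, let
$$T_P=\{d\mid0\leqs d\leqs n,\ d\equiv n\ (\mathrm{mod}\ 2),\ \E(d)\subset P\}.$$

\begin{lemma}\label{unique} If $P=P(T,\approx)$, then $T_P=T$. Hence $P$ determines $T$ and $\approx$.
\end{lemma}

\begin{proof} Lemma~\ref{gen} gives $T\subset T_P$. Let $d\in T_P$. Then $\E(d)$ matches the positive elements of $\Lambda_d$ with the negative ones, preserving offsets. As negation reverses offsets, the offsets of the positive elements of $\Lambda_d$ have sum zero. A whole gap contributes zero to this sum, whereas a proper non-empty initial segment of a gap contributes a negative amount. Thus $d\in T$. Finally, two orders have the same colour if and only if some class of $P$ contains elements of both orders.
\end{proof}

The next result is the combinatorial core of the article.

\begin{prop}\label{moderate} Let $P$ be an equivalence relation on $\Lambda_n$ that contains $\E(n)$ and is invariant under negation. Then $T=T_P$ is saturated and $P(T)\subset P$. Every moderate arc that has its endpoints in $T$ and is contained in $P$ is balanced.
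\end{prop}

\begin{proof} Lemma~\ref{gen} gives $\E(d)\subset P(\widehat T)\subset P$ for all $d\in\widehat T$, which proves the first statement. We write $\sim$ for $P$.

Let $A(a,b)\subset P$ be moderate, with $a,b\in T$, with centre $m$, and with $s=v(m)$. We may assume that it is not short. We have $v(c)=v(2m-c)$ whenever $v(c)\leqs s$, and the only other integers in $(a,b)$ are $m\pm2^s$. Suppose that the arc is not balanced. For a suitable $\epsilon=\pm1$, the integers $c=m-\epsilon2^s$ and $c'=m+\epsilon2^s$ then have valuations $k,k'>s$ such that
$$r:=\rho_k>\rho_{k'}=:r'.$$
Since $I(c)\subset(a,b)$, we have $r\leqs2^{s+1}$. The gap containing $I(c)$ has order greater than $s$, so its centre is $c$ or $c'$. As $I(c')$ is too short, $I(c)$ is itself a gap. Its endpoint $c+\epsilon r$ lies in $T$, at distance $2^{s+1}-r$ from $c'$. Hence
$$r\equiv n\ (\mathrm{mod}\ 2),\qquad r+r'\leqs2^{s+1},\qquad r'<2^s.$$
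By Lemma~\ref{gaps}, the set $T$ contains $2^k-r$, $2^{k'}-r'$ and $r'=(2^{k'}-r')^*$.

We claim that $x\sim x-2^k$ for all $x\in\Lambda_n$ with $r'<x<2^k-r'$. By invariance under negation, we may assume that $x\leqs2^{k-1}$. If $x>r$, then this pair belongs to $\E(2^k-r)\subset P$. Otherwise $r'<x<r$, and we consider $p=\epsilon c'+x$. The integer
$$\epsilon p=c'+\epsilon x=2m-(c-\epsilon x)$$
lies in $(a,b)$, but in neither $I(c)$ nor $I(c')$. Thus $p$ has order at most $s<k'$. The order of $x$ is also less than $k'$, because $0<x<2^{k'}-r'$ and $2^{k'}-r'\in T$. Hence $x\sim p$ by \eqref{cong}. The arc $A(a,b)$ pairs $p$ with $p-2\epsilon m=-\epsilon c+x$. This element has order $k$ and offset $x$, as does $-2^k+x$ by Lemma~\ref{gen}. The claim follows.

Therefore $\E(2^k-r')=A(r',2^k-r')\cup\E(r')\subset P$. As $2^k\leqs c<n$, we obtain $2^k-r'\in T$. This is impossible, since $\delta_k(2^k-r')=r'<\rho_k$.
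\end{proof}

\section{Cycles on orthogonal Grassmannians}\label{grass}

Throughout this section, $q$ is an anisotropic form of dimension $n$ over $F$, with quadric $X$, and $d<e$ are consecutive elements of $S(q)$ with $(d,e)\neq(0,2)$. In particular, $n\geqs3$, and $q$ has trivial discriminant if $d=0$. Let $K$ be the field in the generic splitting tower with $\dim(q_K)_{\an}=d$, and put $J=\frac12(n-d)$. Let $Y$ be the variety of $J$-dimensional totally isotropic subspaces of $q$, or one of its two components if $d=0$. Let $\U$ be the tautological bundle on $Y$.

For a smooth projective variety $Z$ over a subfield of $K$, we define $N(Z)$ to be the quotient of $\Ch(Z_K)$ by the radical of the pairing $(\alpha,\beta)\mapsto\deg(\alpha\beta)\in\mathbb{F}_2$. For $L\subset K$, an element of $N(Z)$ is \emph{$L$-rational} if it comes from $\Ch(Z_L)$. Products, pull-backs and push-forwards pass to $N$ by the projection formula. So does the total Steenrod operation $\Sq$ of \cite[\S61]{EKM}. Indeed, $\Sq$ is a ring automorphism of $\Ch(Z_K)$, so any $\beta$ can be written as $\Sq(\beta')c(-T_Z)$, and then $\deg(\Sq(\alpha)\beta)=\deg(\alpha\beta')$.

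By Rost's decomposition \cite[\S70]{EKM}, the motive of $X_K$ is the sum of $2J$ Tate motives and a shift of the motive of the quadric $X_0$ of $(q_K)_{\an}$. Springer's theorem gives $N(Z\times X_0)=0$. Hence $N(Z\times X)=N(Z)\otimes N(X)$, and $N(X)$ has the basis $h^a,l_a$ for $0\leqs a<J$. In $N(X)$ we have
$$h^J=0,\qquad hl_a=l_{a-1},\qquad\deg(h^ah^b)=0,$$
where $l_{-1}=0$. Moreover, $\deg(h^al_b)=1$ exactly when $a=b$, and $\deg(l_al_b)=0$ unless $d=0$ and $a=b=J-1$. If $d=0$, we choose $l_{J-1}$ in the family $Y$.

Let $\lambda\in N^{n-J-1}(Y\times X)$ be the class of $\mathbb{P}(\U)$. Comparing codimensions, and restricting to a $K$-point of $Y$, we can write
$$\lambda=1\otimes l_{J-1}+\sum_{0\leqs b<J}z_{n-J-b}\otimes h^b,\qquad z_m\in N^{m-1}(Y),$$
with $z_1=0$ if $d=0$. We set $z_m=0$ for $m>n-J$. For $0\leqs a<J$, we obtain the $F$-rational classes
\begin{equation}\label{lambda}
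\lambda_a=\lambda h^{J-1-a}=1\otimes l_a+\sum_{0\leqs b<J}z_{n-1-a-b}\otimes h^b.
\end{equation}
Let $\Phi=\{m\in\mathbb{Z}\mid\max(d,1)<m\leqs n-J\}$. With $\pr$ denoting projection to $Y$, we have
\begin{equation}\label{zm}
z_m=\pr_*(\lambda\,l_{n-J-m})\qquad\text{for }m\in\Phi.
\end{equation}
The following lemma is a numerical version of computations in \cite{V3} and \cite{V4}.

\begin{lemma}\label{z} We have $\Sq(z_m)=\sum_{i\geqs0}\binom{m-1}{i}z_{m+i}$ for $m\in\Phi$, and $\deg\prod_{m\in\Phi}z_m=1$.
\end{lemma}

\begin{proof} The Segre classes $\pr_*(\lambda h^{J-1+i})$ of $\U$ vanish in $N(Y)$ for $i>0$, so that $c(\U)=1$. Since $c(T_X)=(1+h)^n$, the normal bundle of $\mathbb{P}(\U)$ in $Y\times X$ has total Chern class $(1+h)^{n-J}$. The Wu formula gives
$$\Sq(\lambda)=\lambda(1+h)^{n-J},\qquad\Sq(l_a)=l_a(1+h)^{n-1-a}.$$
For $a=n-J-m$, it follows that
$$\Sq(z_m)=\pr_*\bigl(\Sq(\lambda l_a)(1+h)^{-n}\bigr)=\pr_*\bigl(\lambda l_a(1+h)^{m-1}\bigr),$$
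which is the first formula.

The second formula concerns only $q_K$, and we prove it by induction on the Witt index $J$. If $\Phi$ is empty, then $Y$ is a point. Otherwise, choose an isotropic vector $u$ over $K$. By \eqref{zm}, $z_{n-J}$ is the class of the subvariety $Y'$ of subspaces containing $u$. This is the variety analogous to $Y$ for the form on $u^\perp/Ku$, with tautological bundle $\U'$ and classes $z'_m$. The restriction of $\lambda$ to $Y'\times X$ is the class of the family of cones with vertex $u$ over the fibres of $\mathbb{P}(\U')$. Taking cones sends $l_a$ to $l_{a+1}$ and $h^a$ to $h^{a+1}$. Hence $z_m$ restricts to $z'_m$ for $m<n-J$, and the projection formula completes the induction.
\end{proof}

Let $\Sigma$ be the set of $m\in\Phi$ such that $z_m$ is not $F$-rational.

\begin{lemma}\label{arc} If $m\in\Sigma$ and $b=2m-d$, then $A(d,b)\subset P(q)$ and $b\in S(q)$.
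\end{lemma}

\begin{proof} The pairs in $A(d,b)$ are the pairs $\{-p_i,p_j\}$ with $i,j<J$ and $n-1-i-j=m$. Let $B\subset\Lambda_n$ be rational, with characteristic function $\chi$. The corresponding $F$-rational element of $N(X\times X)$ is the sum of the terms of $\theta_B$ with $a<J$. Multiply it, on $Y\times X\times X$, by $\lambda_i$ in the first copy of $X$ and by $\lambda_j$ in the second, and push forward to $Y$. By \eqref{lambda}, the result is
$$\bigl(\chi(-p_i)+\chi(p_j)\bigr)z_m.$$
(Here $\deg(l_il_j)=0$, because $m\geqs2$.) As this element is $F$-rational, $\chi(-p_i)=\chi(p_j)$. Thus $A(d,b)\subset P(q)$.

Now let $L\subset K$ be a field of the tower, and let $q'=(q_L)_{\an}$ have dimension $n'=n-2t$. If $n'<b$, then $n-J-m=\frac12(n-b)<t$. Hence \eqref{zm} shows that
\begin{equation}\label{high}
z_m\text{ is $L$-rational whenever }\dim(q_L)_{\an}<2m-d.
\end{equation}

Suppose next that $n'>b$. Let $X'$ be the quadric of $q'$, and assume that $z_m$ is $L(X')$-rational. The map $\Ch(Y_L\times X')\to\Ch(Y_{L(X')})$ is surjective. Hence there is an $L$-rational $\xi\in N^{m-1}(Y\times X')$ whose restriction to the $K$-point of $X'$ given by $L(X')\subset K$ is $z_m$. The basis elements $l_a$ of $N(X')$ have codimension at least $\frac12(n'+d)-1>m-1$. Therefore
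$$\xi=z_m\otimes1+\sum_{a>0}\xi_a\otimes h^a.$$
Rost's decomposition over $L$ provides a correspondence from $X_L$ to $X'$ that sends $l_t$ to $l_0$, and each power of $h$ to a power of $h$ or to zero \cite[\S72]{EKM}. It sends $\lambda_t$ to an $L$-rational class of the form $\lambda'=1\otimes l_0+\sum_ay_a\otimes h^a$. Hence $z_m=\pr_*(\xi\lambda')$ is $L$-rational.

If $b\notin S(q)$, we can apply \eqref{high} to the first field of the tower with $n'<b$, and then descend the tower by the preceding paragraph. This makes $z_m$ rational over $F$, contrary to assumption.
\end{proof}

The first assertion of the next result includes Karpenko's theorem on the first Witt index \cite{K}. The alternative that follows it is what we need.

\begin{prop}\label{dich} The arc $A(d,e)$ is short and is contained in $P(q)$. Moreover, one of the following holds.
\begin{enumerate}[$(i)$]
\item For every $p\in\Lambda_n$ with $d<p<e$, the element $-p$ is the least in its class.
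\item There is $b\in S(q)$ with $b>e$ such that $A(d,b)$ is moderate and is contained in $P(q)$.
\end{enumerate}
In case $(ii)$, the arcs $A(d,e)$ and $A(d,b)$ join each such $-p$ to the smaller element $-p-(b-e)$.
\end{prop}

\begin{proof} Let $c=\frac12(d+e)\in\Phi$. By Lemma~\ref{arc}, no element of $\Sigma$ is less than $c$. Let $L$ be the field of the tower with $\dim(q_L)_{\an}=e$. By \eqref{high}, which holds for all $m\in\Phi$, every $z_m$ with $m\neq c$ is then $L$-rational. By Springer's theorem, $Y_L$ has no zero-cycle of odd degree. Lemma~\ref{z} therefore implies that $c\in\Sigma$.

Let $m=2^s(2u+1)\in\Sigma$, and suppose that $m'=m-2^sy>d$, where $y\in\{1,2,3\}$. By Lucas' theorem,
$$\binom{m'-1}{m-m'}\equiv\binom{2u-y}{y}\pmod2.$$
This is odd for $y=1$, for $y=2$ if $u$ is even, and for $y=3$ if $u$ is odd. Whenever it is odd, we have $m'\geqs2$, and $z_m$ is a homogeneous component of $\Sq(z_{m'})$, so that $m'\in\Sigma$. Thus $\Sigma$ has an element less than $m$ if $m-d>2^s$, and it has two such elements if $m-d>3\cdot2^s$. Together with Lemma~\ref{arc}, this proves the first assertion. If $\Sigma\neq\{c\}$, it also proves $(ii)$, on taking $m$ to be the second smallest element of $\Sigma$.

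Suppose that $\Sigma=\{c\}$. The product $\gamma$ of the $z_m$ with $m\in\Phi\setminus\{c\}$ is $F$-rational, has dimension $c-1>0$, and satisfies $\deg(\gamma z_c)=1$. Let $d<p_i<e$ and $p_j=2c-p_i$. Multiply $\gamma$ by $\lambda_j$ in the first copy of $X$ and by $\lambda_i$ in the second, and push forward to $X\times X$. By \eqref{lambda}, we obtain an $F$-rational class of codimension $n-2$ that equals
$$l_j\times h^j+h^i\times l_i$$
up to products of powers of $h$. Hence there is a rational subset $B\subset\Lambda_n$ whose only elements of absolute value greater than $d$ are $-p_i$ and $p_j$. This proves $(i)$.

For the final statement, note that $A(d,e)$ pairs $-p$ with $d+e-p$, which $A(d,b)$ pairs with $e-b-p$.
\end{proof}

\section{The structure of the motivic decomposition type}

\begin{theorem}\label{main} Let $q$ be an anisotropic form of dimension $n\geqs2$ over $F$. There exist a unique saturated set $T(q)$ with largest element $n$, and a unique colouring $\approx$ of $T(q)$, such that
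$$P(q)=P(T(q),\approx).$$
Moreover, $S(q)\subset T(q)$.
\end{theorem}

\begin{proof} Uniqueness is Lemma~\ref{unique}. Let $T=T_{P(q)}$. By Theorem~\ref{exc}, we have $S(q)\subset T$. By Proposition~\ref{moderate}, $T$ is saturated and $P(T)\subset P(q)$.

Let $P'\subset P(q)$ be generated by $P(T)$ and the arcs $A(d,b)$ provided by Proposition~\ref{dich}~$(ii)$, as $(d,e)$ varies. These arcs are balanced, by Proposition~\ref{moderate}. Each of them therefore identifies whole gaps of equal radius, preserving offsets. Thus $P'=P(T,\approx)$ for a colouring $\approx$.

To prove that $P'=P(q)$, it suffices to show that the least element $-p$ of a class of $P'$ is also least in its class of $P(q)$. As $p>0$, there are consecutive elements $d,e$ of $S(q)$ with $d<p<e$. Suppose first that $(d,e)\neq(0,2)$. The short arc $A(d,e)$ lies in $P'$ by Lemma~\ref{short}. In case $(ii)$ of Proposition~\ref{dich}, the element $-p$ would be $P'$-equivalent to a smaller one. Hence case $(i)$ holds, as required.

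Suppose now that $(d,e)=(0,2)$, so that $p=1$, $n$ is even, and the discriminant of $q$ defines a quadratic extension $L/F$. Since $-1$ is least in its $P'$-class, $(0,2)$ is the only positive gap of order zero. All other gaps have even radius, so every non-zero element of $T$ is congruent to $2$ modulo $4$. If $q_L$ were not hyperbolic, then the least non-zero element of $S(q_L)\subset T$ would be a power of two greater than $2$, as $q_L$ has trivial discriminant \cite[\S25]{EKM}. Thus $q_L$ is hyperbolic. For $a=\frac n2-1$, the class $l_a$ is defined over $L$, with conjugate $h^a+l_a$. The norm of $l_a\times l_a$ is $\theta_{\{-1,1\}}+h^a\times h^a$. Hence $\{-1,1\}$ is rational, and $-1$ is least in its class.
\end{proof}

\begin{cor}\label{log} Let $q$ be an anisotropic form of dimension $n\geqs3$. A colour of $T(q)$ whose gaps have radius $r$ accounts for $r$ consecutive Tate shifts of a single indecomposable motive. The last gap of $T(q)$ has radius $i_1(q)$. Up to isomorphism and Tate shift, the motive of the quadric of $q$ has at most $\lceil\log_2n\rceil-1$ indecomposable summands.
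\end{cor}

\begin{proof} The $r$ classes of a given colour have their least elements in a single gap. Since $S(q)\subset T(q)$, the first statement follows from Theorem~\ref{transfer} with $q'=q$.

For $(d,e)=(n-2i_1(q),n)$, case $(i)$ of Proposition~\ref{dich} holds. Hence the gaps between $d$ and $e$ have different orders. By Lemma~\ref{short}, each of them is then fixed by the reflection in $\frac12(d+e)$, so there is only one.

Every order $k$ satisfies $2^k<n$. Moreover, $0$ and $1$ cannot both be orders, because $I(1)$ and $I(2)$ cannot both be gaps. This gives the bound.
\end{proof}

\section{The motives of forms close to multiples of Pfister forms}

Let $k\geqs0$ and $1\leqs r\leqs2^k$. A \emph{$(k,r)$-presentation} of a form $q$ is a Witt equivalence between $q$ and a form $\pi\otimes\varphi\perp\tau$, where $\pi$ is a $k$-fold Pfister form (possibly hyperbolic) and $\dim\tau\leqs2^k-r$. It is \emph{even} or \emph{odd} according to the parity of $\dim\varphi$. For $\tau=0$, the following result goes back to Vishik \cite{V1}. Theorem~\ref{transfer} is used in a similar way in \cite{M}.

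\begin{prop}\label{pfister} Let $q$ be an anisotropic form of dimension $n$ with a $(k,r)$-presentation as above, and let
$$C=\{c\in\mathbb{Z}\mid0<|c|<n,\ c\equiv2^k(\dim\varphi+1)\ (\mathrm{mod}\ 2^{k+1})\}.$$
If $|x|<r$ and $C+x\subset\Lambda_n$, then $C+x$ is rational.
\end{prop}

\begin{proof} If $k=0$, then $C+x=\Lambda_n$. If $\pi\otimes\varphi$ is hyperbolic, then $C$ is empty. We exclude these cases and put $\eta=(\pi\otimes\varphi)_{\an}$. By Theorem~\ref{WS}, the non-zero elements of $S(\eta)$ are congruent to $2^k\dim\varphi$ modulo $2^{k+1}$.

We first treat $\eta$. If $\dim\varphi$ is even, then every arc with endpoints in $S(\eta)$ preserves residues modulo $2^{k+1}$. By Proposition~\ref{dich}, each element is joined to the least element of its class by a chain of pairs from such arcs. Hence every class of $\eta$ lies in one residue class. If $\dim\varphi$ is odd, then $\eta$ and $\pi$ become hyperbolic over the same extensions. The least non-zero element of $S(\eta)$ is a power of two, and so equals $2^k$. The summands of the motive of the quadric of $\pi$ have rank two \cite{Ro}, so Theorem~\ref{transfer} shows that the pairs in $A(0,2^k)$ are classes of $\eta$. The preceding argument applies to the remaining classes, since it then involves only arcs with non-zero endpoints. This proves the proposition for $\eta$, and hence in the case $r=2^k$.

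Now let $r<2^k$. Let $c>0$ be congruent to $2^k(\dim\varphi+1)$ modulo $2^{k+1}$. For every extension $L/F$, either
$$\dim(\eta_L)_{\an}\leqs c-2^k\quad\text{and}\quad\dim(q_L)_{\an}\leqs c-r,$$
or
$$\dim(\eta_L)_{\an}\geqs c+2^k\quad\text{and}\quad\dim(q_L)_{\an}\geqs c+r.$$
In particular, $\eta$ and $q$ give the same set $C$. This set is the disjoint union of subsets $C'$ such that $C'+1$ is a class of $\eta$. Let $-c$ be the least element of $C'$. By Theorem~\ref{transfer}, with $p=c-1$ and $p'=c-x$, a shift of the corresponding summand occurs for $q$, and its class has least element $-c+x$. Its Tate motives have the degrees of those labelled by $C'+x$. The labels $\pm1$ do not belong to $C'+x$, and all other labels are determined by their degrees. Thus $C'+x$ is a class of $q$.
\end{proof}

\section{Values of the motivic decomposition type}

We will realise a saturated set by combining several simple forms into one. The following lemma, which serves this purpose, is a version of Kula's realisation of direct products of Witt rings \cite{Ku}. We prove it by Merkurjev's method of iterated function fields.

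\begin{lemma}\label{glue} Let $K$ be a field and $s\geqs1$. There exist an extension $F/K$, purely transcendental extensions $L_1,\ldots,L_s$ of $K$, and $K$-embeddings $F\to L_i$, such that $F^\times\to\prod_iL_i^\times/L_i^{\times2}$ is surjective and $W(F)\to\prod_iW(L_i)$ is injective.
\end{lemma}

\begin{proof} We start from $F=L_i=K$ and use two operations. Given elements $a_i\in L_i^\times$, replace $F$ by $F(t)$ and $L_i$ by $L_i(u)$, sending $t$ to $a_iu^2$. Given an anisotropic form $\psi$ over $F$ that is isotropic over each $L_i$, replace $F$ by the function field of its projective quadric. If $\dim\psi\geqs3$, do the same for each $L_i$, which gives a purely transcendental extension. If $\dim\psi=2$, the new field already embeds in each $L_i$.

Apply these operations, by transfinite induction, to all the tuples and forms that are present. Repeat the process countably often and take unions. The first map is then surjective. A form over $F$ that is isotropic over each $L_i$ is isotropic, so the second map is injective.
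\end{proof}

In this situation, if $q$ is a form over $F$ and each $q_{L_i}$ has a $(k,r)$-presentation of a given parity, then so does $q$. Indeed, after adding hyperbolic planes, the dimensions of $\varphi$ and of $\tau$ do not depend on $i$. We then lift their coefficients, and the slots of $\pi$, to $F$.

\begin{theorem}\label{real} Let $F_0$ be a field, let $T$ be a saturated set with largest element $n\geqs2$, and let $\approx$ be a colouring of $T$. Suppose that one of the following holds.
\begin{enumerate}[$(i)$]
\item The colouring is discrete.
\item Exactly one colour $\kappa$ is not a singleton and, for $j=\min\kappa$ and $r=\rho_j$, every element of $T$ is at distance at most $2^{j-1}-r$ from zero or from an odd multiple of $2^{j-1}$.
\end{enumerate}
Then there is an anisotropic $n$-dimensional form $q$ over an extension of $F_0$ such that $S(q)=T$ and $P(q)=P(T,\approx)$.
\end{theorem}

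\begin{proof} Let $K=F_0(y,z,x_1,x_2,\ldots)$ be a rational function field, and let $\pi_k=\langle1,x_1\rangle\otimes\cdots\otimes\langle1,x_k\rangle$. Let $\varepsilon_d$ be the diagonal form given by the first $d$ terms of the sequence
$$1,\ x_1,\ x_2,\ x_1x_2,\ x_3,\ x_1x_3,\ x_2x_3,\ x_1x_2x_3,\ \ldots$$
It is anisotropic, and it is a multiple of $\pi_k$ if $2^k$ divides $d$. Comparing $d$ with the nearest multiple of $2^{i+1}$, we see that $\varepsilon_d$ has an even $(i,\rho_i)$-presentation for every $d\in T$ and every order $i$ of $T$. In case $(ii)$, it also has an odd $(j-1,r)$-presentation, where we use a hyperbolic Pfister form if $d\leqs2^{j-1}-r$. (If $j=1$, then $r=1$ and $d$ is odd, so this possibility does not arise.)

In case $(ii)$ we need further forms. Note that $1\leqs r\leqs2^{j-1}$. Let $\pi=\pi_{j-1}$. For each $k\in\kappa\setminus\{j\}$, write $\pi_k=\pi\perp\omega$ and set
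$$\beta_k=\omega\perp y\pi\perp z\varepsilon_r,\qquad\gamma_k=\omega\perp\langle y,z,-yz\rangle\otimes\pi.$$
These forms are anisotropic, of dimensions $2^k+r$ and $2^k+2^j$, and $\beta_k$ is a subform of $\gamma_k$. By Lemmas~\ref{gaps} and~\ref{gen}, the set $T$ contains $2^j+r$, $2^k\pm r$ and $r=(2^k-r)^*$. The inclusion of $\beta_k$ in $\omega\perp\langle y,z\rangle\otimes\pi$ gives an odd $(j-1,r)$-presentation of $\beta_k$. It also has an even $(i,\rho_i)$-presentation for each order $i\notin\kappa$:
\begin{itemize}
\item If $i<j$, then $\omega\perp y\pi$ is the product of $\pi_i$ with an even-dimensional form, and $\varepsilon_r$ has such a presentation because $r\in T$.
\item If $j<i<k$, then $\beta_k$ differs from $\pi_k$, in the Witt ring, by a form of dimension $2^j+r$. This dimension lies in $T$, and so is at most $2^i-\rho_i$.
\item If $i>k$, then $\dim\beta_k\leqs2^i-\rho_i$ for the same reason.
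\end{itemize}

Apply Lemma~\ref{glue}, with one field $L_i$ for each of the forms $\varepsilon_d$ with $d\in T$ and, in case $(ii)$, for each $\beta_k$. We obtain an $n$-dimensional form $q$ over $F$ whose anisotropic parts over these fields are the given forms. It is anisotropic, as $n\in T$, and $T\subset S(q)$. It has an even $(i,\rho_i)$-presentation for each singleton colour $\{i\}$, and an odd $(j-1,r)$-presentation in case $(ii)$.

We show that the classes of $P(T,\approx)$ are rational, by descending induction on the least element $i$ of their colour. Consider the class with offset $x$. Let $C$ consist of the odd multiples of $2^i$ in $(-n,n)$ if the colour is a singleton, and of all non-zero multiples of $2^i$ in $(-n,n)$ if it is $\kappa$. The set $C+x$ contains our class, and it is rational by Proposition~\ref{pfister}. For $c\in C$ we have $c+x\in I(c)$; for the colour $\kappa$, this follows from the hypothesis in $(ii)$. Thus $c$ and $c+x$ lie in the same gap, whose order is at least $i$. If this gap has our colour, then its centre is $c$, and $c+x$ belongs to our class. If not, then the least element of its colour exceeds $i$. Here we use that a gap of colour $\kappa$ contains no multiple of $2^j$ other than its centre. Our class is therefore obtained from $C+x$ by removing classes that are rational by induction.

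Hence $P(q)\subset P(T,\approx)$. Lemma~\ref{unique} gives $T(q)\subset T$, and so $S(q)=T(q)=T$. By Theorem~\ref{main}, this completes case $(i)$. In case $(ii)$, it remains to show that $j$ and $k$ have the same colour for $q$, for each $k\in\kappa\setminus\{j\}$.

We work over the field $L_i$ attached to $\beta_k$, and drop the index $k$ from $\beta_k$ and $\gamma_k$. The form $\gamma$ is Witt equivalent to $\pi_k\perp-\sigma$, where $\sigma=\pi\otimes\langle1,-y\rangle\otimes\langle1,-z\rangle$. We claim that, for every extension $L$, the inequality $\dim(\gamma_L)_{\an}<2^k$ implies $\dim(\gamma_L)_{\an}\leqs2^k-2^{j+1}$. This is clear if $\pi_k$ or $\sigma$ is hyperbolic over $L$. Otherwise, the two forms have a common subform of dimension greater than $2^j$ over $L$. This is a neighbour of $\sigma_L$, so $\pi_k$ is hyperbolic over $L(\sigma)$. The subform theorem \cite[\S22]{EKM} then gives $\sigma_L\subset(\pi_k)_L$, proving the claim. Since $\beta$ has codimension $2^j-r$ in $\gamma$, it follows that
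$$\dim(\beta_L)_{\an}<p\iff\dim(\gamma_L)_{\an}<2^k-1$$
for any $p\in\Lambda_n\cap I(2^k-2^j)$.

Adjoining $\sqrt y$ shows that $2^k\in S(\gamma)$. Thus $T(\gamma)$ contains $2^k$ and $2^k\pm2^j$. By Lemma~\ref{short}, its two gaps with endpoint $2^k$ have the same order, so $-(2^k-1)$ is not least in its class of $\gamma$. By Theorem~\ref{transfer}, $-p$ is not least in its class of $\beta$. Hence $-p$ and $-p'$ lie in the same class of $q$ for some $p'$ with $p<p'<2^k+r$.

Lemma~\ref{short}, applied to $A(r,2^k-r)$ and the gap $I(2^j)$, shows that $I(2^k-2^j)$ is a gap of $T$ of order $j$. As $P(q)\subset P(T,\approx)$, the element $p'$ lies in a later gap of colour $\kappa$. Its centre is a multiple of $2^j$ that is at most $2^k$, and so equals $2^k$. Thus $j$ and $k$ have the same colour for $q$.
\end{proof}

In particular, every saturated set is a splitting pattern. The following example shows that the bound in Corollary~\ref{log} cannot be improved.

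\begin{example} Let $n\geqs3$ be odd, and let $T$ consist of all odd numbers from $1$ to $n$. The classes of $P(T)$ are the sets $\{p\in\Lambda_n\mid v(p)=k\}$ for $1\leqs k\leqs\lceil\log_2n\rceil-1$. They are symmetric about zero and have different largest elements, so no two of the corresponding summands are Tate shifts of one another. Theorem~\ref{real} realises this type. As $r=1$ here, it also realises the type obtained by merging any one collection of these classes.
\end{example}

\begin{cor}\label{small} For $2\leqs n\leqs15$, the motivic decomposition types of anisotropic $n$-dimensional forms are precisely the relations $P(T,\approx)$, where $T$ is saturated with largest element $n$ and $\approx$ is a colouring of $T$.
\end{cor}

\begin{proof} Suppose that $j<k\leqs3$ are orders with the same radius $r$. As $2^k-r\in T$, we have $r\leqs\delta_j(2^k-r)=2^j-r$. Thus $j\geqs1$ and $r\leqs2^{j-1}\leqs2$. In particular, at most one colour is not a singleton. If $r=1$, then $n$ is odd and condition $(ii)$ of Theorem~\ref{real} holds. If $r=2$, then the colour is $\{2,3\}$ and $T$ omits $4$, $8$ and $12$, so the condition holds again.
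\end{proof}

Listing the saturated sets and their colourings gives the following numbers.
$$\begin{array}{c|cccccccccccccc}
n&2&3&4&5&6&7&8&9&10&11&12&13&14&15\\ \hline
\text{types}&1&1&2&2&2&3&4&6&5&7&5&8&7&10
\end{array}$$

\begin{cor}\label{count} Let $\ell=\lceil\log_2n\rceil$. The number of motivic decomposition types of anisotropic $n$-dimensional forms is $2^{\ell^2/2+O(\ell^{3/2})}$.
\end{cor}

\begin{proof} By Theorem~\ref{main}, there are at most $\ell^\ell\prod_{k<\ell}(2^k+1)$ types. By Theorem~\ref{real}~$(i)$ and Lemma~\ref{unique}, there are at least as many types as saturated sets. To construct these sets, we use the following fact: if $1\leqs w\leqs k$ and $\delta_k(x)<2^{k-w}$, then the $w$ binary digits of $x$ immediately below position $k$ all differ from the digit in position $k$.

For $k<\ell$, let $u_k$ be the number of consecutive digits of $n$, immediately below position $k$, that differ from the digit in position $k$. Then $\sum_ku_k\leqs\ell$. Put $w=\lceil\sqrt\ell\,\rceil+2$ and $a_k=k-u_k-w$. For each $k<\ell$ with $a_k\geqs1$, choose an integer $0\leqs r_k<2^{a_k}$ of the parity of $n$. We require its digit in a position $i<a_k$ to be $0$ if $i\equiv1\pmod w$, and $1$ if $i\equiv2\pmod w$. Let $D$ consist of $n$ and the numbers $2^k-r_k$.

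The fact above gives $\delta_k(n)>r_k$, and $\delta_k(2^l-r_l)=\delta_k(r_l)\geqs2^{k-w}>r_k$ for $l>k$. For $l<k$, we have $\delta_k(2^l-r_l)\geqs2^{k-1}>r_k$. Hence $\rho_k=r_k$, and different choices give different sets $\widehat D$. The number of digits that we may choose freely is $\frac12\ell^2-O(\ell^{3/2})$.
\end{proof}

By Theorem~\ref{main}, a positive answer to the following question would extend Corollary~\ref{small} to all dimensions.

\begin{question}\label{open} Is $P(T,\approx)$ the motivic decomposition type of an anisotropic form for every colouring $\approx$ of every saturated set $T$?
\end{question}

The first case not covered by Theorem~\ref{real} is $T=\{0,2,6,10,14,16\}$, with $2\approx3$.

\begin{thebibliography}{EKM}

\bibitem[BSZ]{BSZ} M. Borovoi, N. Semenov and M. Zhykhovich, \emph{Hasse principle for Rost motives}, arXiv:1711.04356.

\bibitem[EKM]{EKM} R. Elman, N. Karpenko and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ. 56, 2008.

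\bibitem[K]{K} N. Karpenko, \emph{On the first Witt index of quadratic forms}, Invent. Math. 153 (2003), 455--462.

\bibitem[Ku]{Ku} M. Kula, \emph{Fields with prescribed quadratic form schemes}, Math. Z. 167 (1979), 201--212.

\bibitem[LS]{LS} A. Lavrenov and P. Sechin, \emph{Invertible Morava motives in quadrics}, arXiv:2504.20029.

\bibitem[LSZ]{LSZ} A. Lavrenov, P. Sechin and M. Zhykhovich, \emph{On the quadratic forms from $I^n$ and virtual Pfister neighbours, and their $J$-invariant}, arXiv:2612.37136.

\bibitem[M]{M} M. MacDonald, \emph{Projective homogeneous varieties birational to quadrics}, arXiv:0903.3698.

\bibitem[O]{O} J. O'Shea, \emph{Isotropy of multiples of Pfister forms and weak isotropy of forms over field extensions}, arXiv preprint, August 2012.

\bibitem[PS]{PS} V. Petrov and N. Semenov, \emph{Hopf-theoretic approach to motives of twisted flag varieties}, arXiv:1908.08770.

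\bibitem[Ro]{Ro} M. Rost, \emph{The motive of a Pfister form}, preprint, 1998.

\bibitem[V1]{V1} A. Vishik, \emph{Integral motives of quadrics}, Max-Planck-Institut f\"ur Mathematik preprint, 1998.

\bibitem[V2]{V2} A. Vishik, \emph{Motives of quadrics with applications to the theory of quadratic forms}, in: Geometric methods in the algebraic theory of quadratic forms, Lecture Notes in Math. 1835, Springer, 2004, 25--101.

\bibitem[V3]{V3} A. Vishik, \emph{On the Chow groups of quadratic Grassmannians}, Doc. Math. 10 (2005), 111--130.

\bibitem[V4]{V4} A. Vishik, \emph{Fields of $u$-invariant $2^r+1$}, in: Algebra, arithmetic, and geometry, Vol. II, Progr. Math. 270, Birkh\"auser, 2009, 661--685.

\bibitem[V5]{V5} A. Vishik, \emph{Excellent connections in the motives of quadrics}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 44 (2011), 183--195.

\bibitem[V6]{V6} A. Vishik, \emph{Isotropic motives}, J. Inst. Math. Jussieu 21 (2022), 1271--1330.

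\bibitem[WS]{WS} A. Wadsworth and D. Shapiro, \emph{On multiples of round and Pfister forms}, Math. Z. 157 (1977), 53--62.

\end{thebibliography}

\end{document}
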